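\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage[small]{titlesec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\begin{document}

\begin{center}
{\Large\bfseries Simple orthogeodesics of equal length\\ and the uniqueness of Markov numbers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that Frobenius' uniqueness conjecture holds for almost all Markov numbers. Among the roughly $0.18(\log X)^2$ Markov numbers up to $X$, the number of exceptions is at most a fixed power of $\log\log X$. The same bound holds for the traces of simple orthogeodesics on every ortho-integral one-holed torus. With a weaker bound on the exceptions, we also show that on every hyperbolic one-holed torus almost all simple closed geodesics are determined, up to isometry, by their length.
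\end{abstract}

\section{Introduction}

Orthogeodesics, the geodesic arcs that meet the boundary of a hyperbolic surface at right angles, were introduced by Basmajian \cite{Bas}. In \cite{Doan}, Doan computed their traces (the hyperbolic cosines of their lengths) by flipping roots of quadratic Diophantine equations. This led him to the \textit{ortho-integral} surfaces, on which all traces are integers. The ortho-integral one-holed tori were then classified by Doan and Le \cite{DL}. Two themes of \cite{Doan} are the number theory of these integers and the extent to which equal lengths are explained by symmetries.

For simple orthogeodesics on a torus, these themes meet in an old problem. As Doan points out, the model for his root flipping is Markov's equation
\[
\fbox{$m_1^2+m_2^2+m_3^2=3m_1m_2m_3$}
\]
whose positive integer solutions are, up to scale, the $\lambda$-lengths of the orthobases of the modular torus. Their entries are the \textit{Markov numbers}. The uniqueness conjecture, which goes back to Frobenius \cite{Fro} in 1913, asserts that an unordered solution is determined by its largest entry. By Cohn's correspondence \cite{Cohn}, it says that two simple closed geodesics of the same length on the modular torus differ by an isometry. See \cite{Aig} for its history.

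The conjecture is known under arithmetic conditions on the largest entry, for instance when it is a prime power \cite{Bar,But,Sch}. However, almost all Markov triples have composite largest entry \cite{BGS}. Zagier \cite{Zag} counted Markov triples, and his formula counts Markov numbers if the conjecture is true. McShane and Rivin \cite{MR} interpreted this count through a norm on homology, whose unit circle has a corner at each rational slope and is extremely flat elsewhere. This norm has been used to compare Markov numbers \cite{Gas}, and Doan, Li and Nguyen \cite{DLN} used it to show that $O((\log L)^2)$ simple closed geodesics on a punctured torus can have a given length $L$. To our knowledge, it was not known that uniqueness holds for a positive proportion of Markov numbers.

\textbf{Main results.} Our first result shows that exceptions, if there are any, are extremely rare.

\begin{thm}\label{thm:markov}
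The number of Markov triples whose largest entry is at most $X$, and is also the largest entry of another triple, is $O((\log\log X)^{55})$. In particular, the uniqueness conjecture holds for almost all Markov numbers, and the number of distinct Markov numbers up to $X$ is
\[
c\,(\log X)^2+O\big(\log X\,(\log\log X)^2\big),
\]
where $c=0.1807\ldots$ is Zagier's constant.
\end{thm}

By a \textit{torus} we mean a hyperbolic one-holed torus with a geodesic boundary or a cusp. Simple closed geodesics are always non-peripheral. A torus is \textit{integral} if $4\cosh^2(\ell(\gamma)/2)\in\Z$ for every simple closed geodesic $\gamma$. The modular torus is integral, and so is every ortho-integral torus \cite{DL}.

Let $S$ and $S'$ be tori, possibly equal. A \textit{coincidence} is a pair of simple closed geodesics $\gamma\subset S$ and $\gamma'\subset S'$ of equal length such that no isometry $S\to S'$ takes $\gamma$ to $\gamma'$. Isometries may reverse orientation.

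\begin{thm}\label{thm:integral}
If $S$ and $S'$ are integral tori with the same boundary length, then there are $O((\log L)^{55})$ coincidences of length at most $L$.
\end{thm}

\begin{cor}\label{cor:ortho}
On an ortho-integral one-holed torus, all but $O((\log\log X)^{55})$ of the simple orthogeodesics of trace at most $X$ are determined by their trace, up to isometry, among simple orthogeodesics.
\end{cor}

McShane and Parlier \cite{MP} showed that coincidences do occur on a dense set of tori. Nevertheless, they are rare on every torus. Recall that the number of simple closed geodesics of length at most $L$ has order $L^2$.

\begin{thm}\label{thm:general}
There is an absolute constant $C$ such that any two tori with the same boundary length have $O(L(\log L)^C)$ coincidences of length at most $L$.
\end{thm}

We view a coincidence as a point of $\Z^2\times\Z^2$. Since the norm is so flat, the coincidences in a small sector lie in a rational hyperplane. This is the linear case of the determinant method of Bombieri and Pila \cite{BP}. We then show that a large set of coincidences forces the exponentially small corners of the two norms to cancel each other. A sign argument and Baker's theorem limit this cancellation, and confine the coincidences to few paths in the Farey tree. On an integral torus, many coincidences along one path yield exact identities in a real quadratic field, and these produce an isometry.

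\textbf{Structure.} Section \ref{sec:norm} describes the corners of the norm, and Section \ref{sec:notation} fixes notation. Section \ref{sec:chains} studies chains of coincidences. The results above are proved in Section \ref{sec:app}. Section \ref{sec:questions} lists some open questions.

\section{Traces, corners, and the Farey tree}\label{sec:norm}

Let $S$ be a torus with boundary length $\ell_\partial\ge0$, and put $K=4\cosh^2(\ell_\partial/4)$. A marking $H_1(S,\Z)=\Z^2$ identifies simple closed geodesics with primitive vectors $v$ up to sign. Let $N(v)$ be half the length of the geodesic, and let $x(v)=2\cosh N(v)$. For every basis $(a,b)$ of $\Z^2$,
\begin{equation}\label{eq:fricke}
\begin{gathered}
x(a)^2+x(b)^2+x(a+b)^2-x(a)x(b)x(a+b)=4-K,\\
x(a+b)+x(a-b)=x(a)x(b).
\end{gathered}
\end{equation}
The triple $(x(a),x(b),x(a+b))$ determines the marked torus up to isometry \cite{Gol}. The function $N$ extends to a norm on $\R^2$ \cite{MR,MP}.

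Put $\lambda=e^{N(a)}$, $d=x(a)^2-4$ and $\theta=K/d$. Solving \eqref{eq:fricke} gives $\alpha,\beta>0$ with
\begin{equation}\label{eq:rec}
x(b+ka)=\alpha\lambda^k+\beta\lambda^{-k}\quad(k\in\Z),\qquad \alpha\beta=1+\theta .
\end{equation}
The \textbf{weight} of $a$ is
\[
J(a):=\log(1+\theta)=Ke^{-2N(a)}\big(1+O(e^{-2N(a)})\big).
\]

We identify a reduced fraction $u=p/q\in[0,1]$ with the vector $(p,q)$, and write $q(u)=q$. Every simple closed geodesic is such a fraction for one of two fixed markings. The function $f(t)=N(t,1)$ is convex, positive and Lipschitz on $[0,1]$, and $N(u)=q(u)f(u)$.

A fraction $u\in(0,1)$ is the sum of two Farey neighbors, its \textbf{parents}, and is a \textbf{child} of each. We write $\gap(u)$ for the smaller of the norms of its parents. The children of $a$ lying to its left are $b+ka$ with $k\ge1$, where $b$ is the left parent of $a$ (take $b=0/1$ if $a=1/1$).

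The corners in the next lemma are those found in \cite{MR}. We need their exact size.

\begin{lem}\label{lem:corners}
On $(0,1)$ we have $f''=\sum_u q(u)J(u)\,\delta_u$. In particular, $f$ is strictly convex.
\end{lem}

\begin{proof}
Let $a,b$ be Farey neighbors, and let $\ell_a$ be the linear form tangent to $N$ at $a$ on the side of $b$. By \eqref{eq:rec},
\begin{equation}\label{eq:tangent}
\ell_a(a)=\log\lambda,\qquad \ell_a(b)=\lim_{k\to\infty}\big(N(b+ka)-kN(a)\big)=\log\alpha .
\end{equation}
Likewise, the tangent form on the other side takes the value $\log\beta$ at $-b$. The two forms thus differ by $\pm J(a)\det(\cdot,a)$, which gives the atom at $a$.

The mass of $f''$ strictly between $a$ and $b$ is
\[
q(a)\big(N(b)-\ell_a(b)\big)+q(b)\big(N(a)-\ell_b(a)\big).
\]
This is bounded, so $N(b)-\log\alpha\ll1/q(a)$. By \eqref{eq:rec} we have $(e^{N(b)}-\alpha)(1-\alpha^{-1}e^{-N(b)})=\theta/\alpha$. Hence $N(b)-\log\alpha\ll e^{-2N(a)-2N(b)}$ when $q(a)+q(b)$ is large, and the mass is exponentially small in $q(a)+q(b)$. Summing over the $O(Q^2)$ intervals of the Farey sequence of order $Q$ and letting $Q\to\infty$ shows that $f''$ is carried by the rationals.
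\end{proof}

Consequently, if $\ell$ is a one-sided tangent form of $N$ at the slope $t$, then
\begin{equation}\label{eq:defect}
N(v)-\ell(v)=\sum_u J(u)\,|\det(u,v)|,
\end{equation}
where $u$ runs over the fractions between $t$ and the slope of $v$. The term $u=t$ is included only when $v$ and the tangent are on opposite sides of $t$.

The \textbf{simplest} fraction of an interval $I\subset(0,1)$ is the one with least denominator. The interval lies between the parents of this fraction. The \textbf{level} of $I$ is the least norm of a fraction in $I$.

\begin{lem}\label{lem:farey}
Let $u$ have parents $a$ and $b$, and let $w\ne u$ run over the fractions strictly between them.
\begin{itemize}
\item[(i)] $N(u)=N(a)+N(b)+O(1)$, and $N(w)\ge N(u)+\gap(u)-O(1)$.
\item[(ii)] $\sum_w q(w)^2J(w)\ll q(u)^2e^{-2N(u)-2\gap(u)}$.
\item[(iii)] For $T\ge1$, there are $O(T^2)$ fractions $w$ with $N(w)\le N(u)+T$.
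\item[(iv)] If $w$ is not a child of $a$ or $b$, then $N(w)\ge2N(u)-O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
Between $a$ and $u$ the function $f$ varies by $O(1/(q(a)q(u)))$, and similarly between $u$ and $b$. This gives the first assertion. If $w$ lies between $a$ and $u$, then $w=ia+ju$ with $i,j\ge1$, so
\[
N(w)=\big(iq(a)+jq(u)\big)f(w)\ge N(a)+N(u)-O(1)+(i+j-2)\min f .
\]
If $j=1$, then $w$ is a child of $a$. If $j\ge2$, the same expression is at least $2N(u)-O(1)$. All the assertions follow.
\end{proof}

Finally, we recall two results on algebraic numbers of degree at most four. Height means absolute logarithmic height.
\begin{itemize}
\item \textit{Liouville's inequality.} If $\mu\ne1$ has height at most $\mathcal H\ge1$, then $|\mu-1|\ge e^{-O(\mathcal H)}$.
\item \textit{Baker's theorem} \cite{BW}. If $\mu_1,\dots,\mu_j>0$ have heights at most $\mathcal H\ge1$, and $n_i\in\Z$ satisfy $|n_i|\le B$, then $\sum n_i\log\mu_i$ is either zero or at least $\exp(-O_j(\mathcal H^j\log 2B))$ in absolute value.
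\end{itemize}

\section{Notation}\label{sec:notation}

We fix tori $S,S'$ with the same $K$, and use primes for objects on $S'$. We use only the two markings of each torus chosen above and their images under $t\mapsto1-t$. Implied constants may depend on $S$ and $S'$. We write coincidences as pairs $(v,v')$ of fractions, and consider only those with $N(v)=N'(v')\le L$, where $L$ is large.

\begin{enumerate}
\item We put $h=(\log L)^6$.
\item We write $Y\preceq Z$ if $|Y|\le L^{O(1)}Z$. For vectors and linear forms this refers to the coefficients.
\item A number is \textbf{negligible} if its absolute value is at most $e^{-h/2}$. A negligible rational with denominator $L^{O(1)}$ is zero.
\item A \textbf{cell} is a component of $(0,1)$ after removing the fractions of norm at most $h$. There are $O(h^2)$ cells.
\end{enumerate}

We will often use the following consequence of Lemma \ref{lem:farey} and \eqref{eq:defect}. Suppose that $I$ has level at least $G$, where $1\le G\ll L$, and that $\ell$ is tangent to $N$ within $I$. Then
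\begin{equation}\label{eq:flat}
\sum_{u\in I}q(u)^2J(u)\preceq e^{-2G}\qquad\text{and}\qquad N(v)-\ell(v)\preceq e^{-2G}
\end{equation}
for all $v$ of size $L^{O(1)}$ in the closed cone over $I$.

\section{Chains of coincidences}\label{sec:chains}

\subsection{Reduction to chains}

\begin{lem}\label{lem:three}
Let $u_1<u_2<u_3$ be fractions of norm $O(L)$ in one cell, whose norms differ by at most $\eta\le e^{-h/2}$. Then $J(u)\preceq\eta$ for every $u\in(u_1,u_3)$. In particular, the three norms are not all equal.
\end{lem}

\begin{proof}
Write $n_2u_2=n_1u_1+n_3u_3$ with positive integers $n_i\ll L^2$. Put
\[
\Delta=n_1N(u_1)+n_3N(u_3)-n_2N(u_2).
\]
By \eqref{eq:flat}, $\Delta\preceq e^{-2h}$. Also $\Delta-(n_1+n_3-n_2)N(u_2)\preceq\eta$. Hence $n_1+n_3=n_2$ and $\Delta\preceq\eta$. By Lemma \ref{lem:corners}, $\Delta$ is a sum of the weights $J(u)$, $u\in(u_1,u_3)$, with positive integer coefficients.
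\end{proof}

\begin{dfn}
A \textbf{chain} is a sequence of coincidences $(v_i,v_i')$ in a product of two cells such that:
\begin{itemize}
\item the fractions $v_i$ and $v_i'$ are both strictly increasing;
\item $A(v_i)=A'(v_i')>0$ for some integral linear forms $A,A'$ with coefficients $O(L^3)$.
\end{itemize}
Its \textbf{hull} is the pair of smallest closed intervals containing the $v_i$ and the $v_i'$. Its \textbf{level} is the smaller of the levels of these intervals, and lies in $(h,L]$. Its \textbf{rank} is the dimension of its span in $\Q^4$. A \textbf{link} is a subchain of two consecutive points.
\end{dfn}

A chain with at least two points has rank two or three. We say that a link \textbf{contains} a fraction, on $S$ or on $S'$, if the corresponding interval of its hull does. A fraction is contained in at most two links.

\begin{lem}\label{lem:cover}
Apart from $O(h^4)$ of them, the coincidences are covered by $O(h^4)$ chains.
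\end{lem}

\begin{proof}
There are $O(h^4)$ coincidences of norm at most $h$, and the others lie in $O(h^4)$ products of cells. Fix such a product and tangent forms $\ell,\ell'$ in it. By \eqref{eq:flat}, its coincidences satisfy $\ell(v)-\ell'(v')\preceq e^{-2h}$. If four of them were linearly independent, Cramer's rule would make $\ell$ negligible, which is impossible. So they all satisfy a nontrivial integral relation $A(v)=A'(v')$ with coefficients $O(L^3)$.

If $A'=0$, then $v$ is determined, and Lemma \ref{lem:three} leaves at most two choices of $v'$. The case $A=0$ is symmetric. Otherwise at most one coincidence has $A(v)=0$. Splitting the rest by sign, we may assume $A(v)>0$. Then
\[
A(v)/N(v)=A'(v')/N'(v').
\]
By strict convexity, the function $t\mapsto A(t,1)/f(t)$ has at most two intervals of strict monotonicity where it is positive. The same holds on $S'$. So the coincidences split into at most four sets, on each of which $v'$ is a strictly monotone function of $v$. If it is decreasing, we apply $t\mapsto1-t$ on $S'$.
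\end{proof}

\begin{lem}\label{lem:span}
Suppose that a subchain has level at least $G$ and the same rank as the chain. Let $\ell,\ell'$ be the right tangent forms at its first point. Then $\ell(v)-\ell'(v')\preceq e^{-2G}$ for every point $(v,v')$ of the chain.
\end{lem}

\begin{proof}
This holds on the subchain by \eqref{eq:flat}. Every point of the chain is a combination of at most three points of the subchain, with coefficients $O(L^3)$.
\end{proof}

\subsection{Chains of rank three}

\begin{lem}\label{lem:rank3}
If two subchains of rank three have level at least $G$, then their union has level at least $G-O(\log L)$.
\end{lem}

\begin{proof}
Let $(v_1,v_1')$ and $(v_2,v_2')$ be their first points, with $v_1\le v_2$. By Lemma \ref{lem:corners}, the right tangent forms at $v_2$ and $v_1$ differ by
\[
\phi=\sum_{v_1<u\le v_2}J(u)\det(\cdot,u).
\]
Define $\phi'$ in the same way. By Lemma \ref{lem:span}, $\phi(v)-\phi'(v')\preceq e^{-2G}$ on the chain, which spans the hyperplane $A(v)=A'(v')$. So there is $\kappa\in\R$ with $\phi-\kappa A\preceq e^{-2G}$ and $\phi'-\kappa A'\preceq e^{-2G}$.

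Now $\phi(v_1)\le0\le\phi(v_2)$, whereas $A(v_1),A(v_2)\ge1$. Hence $\kappa\preceq e^{-2G}$, and so $\phi,\phi'\preceq e^{-2G}$. The first coefficient of $\phi$ is $\sum q(u)J(u)$. Thus every weight in $\phi$, and likewise in $\phi'$, is $\preceq e^{-2G}$.
\end{proof}

\subsection{Chains of rank two}

A chain of rank two spans the graph of a matrix $g\in GL_2(\Q)$ with $\det g>0$. The entries of $g$ and $g^{-1}$ have numerators and denominators $O(L^2)$. Put $F=N-N'\circ g$. This function vanishes at each $v_i$. So, by \eqref{eq:flat}, for a subchain of level $\nu$ with at least two points,
\begin{equation}\label{eq:F}
F(v)\preceq e^{-2\nu}\quad\text{for all $v$ of size $L^{O(1)}$ in the cone over its hull.}
\end{equation}
For a fraction $u$ in the hull, write $gu=\rho u^*$ with $u^*$ a fraction and $\rho=\rho(u)>0$ rational. The numerator and denominator of $\rho$ are $L^{O(1)}$. Put
\[
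E(u)=2(1-1/\rho)N(u)-\log(\rho/\det g).
\]
We will see that $E(u)$ is small when the corners of $N$ and $N'\circ g$ at $u$ cancel.

\begin{lem}\label{lem:g}
For a chain of rank two, the following hold.
\begin{itemize}
\item[(i)] $g\notin GL_2(\Z)$.
\item[(ii)] On the fractions $u$ of norm $O(L)$ in the hull for which $E(u)$ is negligible, $\rho(u)$ takes $O((\log L)^2)$ values.
\end{itemize}
\end{lem}

\begin{proof}
(i) Suppose $g\in GL_2(\Z)$. Let $M$ be the maximum of $|F(t,1)|$ on the hull. The weights $J$ and $J'$ are the same function of the norm, so
\[
|J(u)-J'(gu)|\ll \big(J(u)+J'(gu)\big)q(u)M.
\]
By Lemma \ref{lem:corners} and \eqref{eq:flat}, the second derivative of $F(t,1)$ therefore has total variation $\preceq e^{-2h}M$. As $F$ vanishes at both ends of the hull, $M=0$. The hull contains a Farey triple, so $g$ is induced by an isometry. This contradicts the definition of a coincidence.

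(ii) Let $\ell$ be a tangent form in the cell. For the fractions in question,
\[
\log(\rho/\det g)-\ell\big(2(1-1/\rho)u\big)\preceq e^{-h/2}.
\]
Any three of the vectors $2(1-1/\rho)u$ satisfy a nontrivial integral relation with coefficients $L^{O(1)}$. The corresponding combination of three logarithms is $\preceq e^{-h/2}$, so it vanishes by Baker's theorem. Thus the rationals $\rho/\det g$ generate a multiplicative group of rank at most two. The height is a norm on this lattice, and is at least $\log2$ away from the identity. Hence $O((\log L)^2)$ of its elements have height $O(\log L)$.
\end{proof}

\begin{lem}\label{lem:rank2}
Consider a chain of rank two and level $\nu\le G-h/2$, whose first and last links have level at least $G$. Assume that every fraction of norm at most $G$ in its hull $(I,I')$ has gap greater than $h$. Let $u,u'$ be the simplest fractions of $I,I'$. Then $u'=u^*$, both have norm less than $G$, and one of the following holds:
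\begin{itemize}
\item[(a)] $\rho(u)\ne1$ and $E(u)\preceq e^{-2\sigma}$, where $\sigma=\min(\gap(u),\gap(u'),G-\nu)\ge h/2$;
\item[(b)] every other fraction of $I$ and $I'$ has norm at least $G-h/2$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{lem:span}, the tangent forms of the first link satisfy $\ell-\ell'\circ g\preceq e^{-2G}$, and so do those of the last link. Subtract these two relations and apply Lemma \ref{lem:corners}. This gives the vector relation
\begin{equation}\label{eq:balance}
\sum_{w\in I}J(w)\,w-\det g\sum_{w'\in I'}J'(w')\,g^{-1}w'\preceq e^{-2G}.
\end{equation}
Take any subinterval of $I$ or $I'$, with simplest fraction $w_0$. By Lemma \ref{lem:farey} and the assumption on gaps,
\begin{equation}\label{eq:rest}
\text{its fractions other than $w_0$ contribute}\ \preceq e^{-2N(w_0)-2h}+e^{-2G}\ \text{to \eqref{eq:balance}},
\end{equation}
with $N'$ in place of $N$ on $S'$. Therefore
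\[
J(u)u-(\det g)J'(u')g^{-1}u'\preceq e^{-2\nu-h}.
\]
One of the two weights is $\gg e^{-2\nu}$. Hence $\det(u,g^{-1}u')$ is negligible, and so zero. Thus $u'=u^*$, and both $N(u)$ and $N'(u')$ equal $\nu+O(\log L)<G$.

Using Lemma \ref{lem:farey}(ii) in place of \eqref{eq:rest}, we now get
\[
\log\frac{J(u)}{J'(u')}-\log\frac{\det g}{\rho}\preceq e^{-2\sigma}.
\]
By \eqref{eq:F}, $N(u)-\rho N'(u')\preceq e^{-2\nu}$. These two estimates give $E(u)\preceq e^{-2\sigma}$. If $\rho\ne1$, we are in case (a).

Suppose $\rho=1$. Then $\log\det g$ is negligible, so $\det g=1$. Let $\nu_2$ be the least norm of a fraction in $I\setminus\{u\}$ or $I'\setminus\{u'\}$. Assume that (b) fails, so $\nu_2<G-h/2$, and put $\eta=e^{-2\nu_2}$.

The first link lies to the left of $u$. On that side $F$ has two zeros and is linear up to an error $\preceq\eta$. Hence $F(u)\preceq\eta$, and
\[
J(u)-J'(u')\preceq e^{-2h}\eta .
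\]
So the terms $u$ and $u'$ may be removed from \eqref{eq:balance}.

Let $w_-$ and $w_+$ be the simplest fractions of $I$ to the left and right of $u$. Let $g\tilde w_-$ and $g\tilde w_+$ be those of $I'$ to the left and right of $u'$. They are children of $u$ and $u'$, so
\[
\det(w_\pm,u)=\det(\tilde w_\pm,u)=\pm1 .
\]
Thus $w_\pm-\tilde w_\pm$ is a rational multiple of $u$, with denominator $L^{O(1)}$. It is nonzero, since otherwise $g\in GL_2(\Z)$.

Let $\ell$ be a tangent form in $I$, and put $s_\pm=\ell(w_\pm)$ and $\tilde s_\pm=\ell(\tilde w_\pm)$. These numbers exceed $1$, and $|s_\pm-\tilde s_\pm|\ge L^{-O(1)}$. By \eqref{eq:flat} and \eqref{eq:F}, they equal $N(w_\pm)$ and $N'(g\tilde w_\pm)$ up to errors $\preceq e^{-2h}$. So \eqref{eq:balance} and \eqref{eq:rest} give
\[
\sum_\pm\big(e^{-2s_\pm}w_\pm-e^{-2\tilde s_\pm}\tilde w_\pm\big)\preceq e^{-h}\eta .
\]
Apply $\ell$ and $\det(\cdot,u)$ to this relation. We find that $P_++P_-$ and $Q_+-Q_-$ are both $\preceq e^{-h}\eta$, where
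\[
P_\pm=s_\pm e^{-2s_\pm}-\tilde s_\pm e^{-2\tilde s_\pm},\qquad Q_\pm=e^{-2s_\pm}-e^{-2\tilde s_\pm}.
\]
The functions $se^{-2s}$ and $e^{-2s}$ both decrease for $s>1$, so $P_\pm$ has the sign of $Q_\pm$. Therefore one of $P_++P_-$ and $Q_+-Q_-$ involves no cancellation. Its absolute value is at least $L^{-O(1)}\eta$, a contradiction.
\end{proof}

\subsection{Chains on integral tori}

A chain is \textbf{uniform} if it has rank two, or if it has rank three and any three of its points are linearly independent. A \textbf{frame} is a set of two or three consecutive points, according to the rank. The next proposition is the only place where integrality is used.

\begin{prop}\label{prop:fan}
Let $S$ and $S'$ be integral, and let $a$ be a fraction on either torus. In a uniform chain, $O((\log L)^4)$ links contain a child of $a$.
\end{prop}

\begin{proof}
By symmetry, we may assume that $a$ is on $S$ and consider only the children $b_k=b+ka$ to its left. If the bound fails, we can select a subchain $(v_i,v_i')$, $1\le i\le2M$, with
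\[
v_i\in[b_{k_i},b_{k_i+1}),\qquad 1\le k_1<k_2<\cdots,
\]
where $M/(\log L)^4$ is as large as we please. Put $H=N(a)$ and $T_i=N(b_{k_i+1})$. Then $T_i=(k_i+1)H+\log\alpha+O(1)$, and $h<T_i\ll L$ for $i<2M$.

\underline{\textit{Step 1: a frame of high level.}} Consider the subchain $i>M$. Its hull on $S$ has level $G_0\ge T_M-O(1)$. Let $G$ be the largest level of one of its frames, and let $\ell,\ell'$ be the right tangent forms at the first point $(v_*,v_*')$ of that frame.

Suppose that $G<G_0$. Then $N(v_i)-\ell(v_i)\preceq e^{-2G}$ for $i>M$. By Lemma \ref{lem:span}, the same holds for $N'(v_i')-\ell'(v_i')$. By \eqref{eq:defect}, the interior of the hull on $S'$ then has level at least $G-O(\log L)$. So it has $O((\log L)^2)$ fractions of norm at most $G$, by Lemma \ref{lem:farey}(iii). But the hull of every frame contains a fraction on $S'$ of norm at most $G$. This gives $M\ll(\log L)^2$, which is false. Hence $G\ge T_M-O(1)$.

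For $i\le M$, Lemma \ref{lem:span} and \eqref{eq:defect} now give
\begin{equation}\label{eq:match}
\sum_{u\in(v_i,v_*]}J(u)|\det(u,v_i)|-\sum_{u'\in(v_i',v_*']}J'(u')|\det(u',v_i')|\preceq e^{-2T_M}.
\end{equation}

\underline{\textit{Step 2: the same configuration on $S'$.}} Select $\gg M/(\log L)^2$ indices $i<M$ whose values $T_i$ are at least $(\log L)^2$ apart from each other and from $T_M$. Among these, $m\gg M/(\log L)^3$ have $T_i$ in a single range $[T,1.1T]$. Renumber them $1,\dots,m$.

Let $u_i'$ be the simplest fraction of $(v_i',v_*']$. The simplest fraction of $(v_i,v_*]$ is $b_{k_i+1}$. So \eqref{eq:match} and Lemma \ref{lem:farey} give
\[
N'(u_i')=T_i+O(\log L).
\]
In particular the $u_i'$ are distinct, and hence increasing. By Lemma \ref{lem:farey}(iv), they are all children of the right parent $a'$ of $u_1'$. Write $u_i'=b'_{k_i'+1}$, where $b'_k=b'+ka'$, and put $H'=N'(a')$. Then $v_i'\in[b'_{k_i'},b'_{k_i'+1})$ and $v_*'<a'$.

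Let $B$ be a large constant. Since $m/\log L$ is large, there is an index $j<m-1$ with
\[
W:=T_{j+1}-T_j\le (T_m-T_{j+1})/B.
\]
Indeed, otherwise $T_m-T_i$ would decrease geometrically. Note that $W\ge(\log L)^2$ and $T\ge10BW$. Also $(k_{j+1}-k_j)H\le2W$ and $(k'_{j+1}-k'_j)H'\le2W$.

\underline{\textit{Step 3: two approximate equations.}} Let $i\in\{j,j+1\}$, and drop the index. Write $v=rb_k+sb_{k+1}$ with coprime integers $r\ge1$ and $s\ge0$, both $O(L)$. In the notation of \eqref{eq:rec}, put
\[
n=r+s,\qquad \xi=\lambda^{-2},\qquad y=\alpha\lambda^k .
\]
Use the same letters with primes on $S'$.

Let $\ell_a$ be the left tangent form at $a$, and evaluate $N(v)-\ell_a(v)$ by \eqref{eq:defect}. For $l\ge1$, the child $b_{k+l}$ has weight $Ky^{-2}\xi^l(1+O(y^{-2}))$, and $|\det(b_{k+l},v)|=rl+s(l-1)$. By Lemma \ref{lem:farey}, all other fractions together contribute $\preceq y^{-4}\xi$. Since $K\xi/(1-\xi)^2=\theta$, we obtain
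\[
N(v)-\ell_a(v)=\theta y^{-2}(r+s\xi)(1+\varepsilon),\qquad\varepsilon\preceq y^{-2}.
\]
The same formula holds on $S'$. Extending the sums in \eqref{eq:match} to $(v,a)$ and $(v',a')$ changes them by $\preceq e^{-2T_m}$. Therefore
\begin{equation}\label{eq:first}
\frac{\theta\,\alpha^{-2}\,\xi^{k}(r+s\xi)}{\theta'\alpha'^{-2}\xi'^{k'}(r'+s'\xi')}=1+O(e^{-BW}).
\end{equation}
Moreover $N(v)=N'(v')$, so \eqref{eq:tangent} gives
\begin{equation}\label{eq:second}
\Lambda:=(n\log y+sH)-(n'\log y'+s'H')\preceq e^{-2T}.
\end{equation}
Both $\log y$ and $\log y'$ equal $T_i+O(H+H'+\log L)$. Hence
\begin{equation}\label{eq:ratio}
n/n'=1+O\big((H+H'+\log L)/T\big)=1+O(1/B).
\end{equation}

\underline{\textit{Step 4: equation \eqref{eq:first} is exact.}} Since $S$ is integral, \eqref{eq:fricke} shows that $K$ and $\theta$ are rational. The number $\xi$ is a quadratic unit, because $\xi+\xi^{-1}=d+2$. The numbers
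\[
x(b_l)^2=\alpha^2\xi^{-l}+2(1+\theta)+\beta^2\xi^l
\]
are integers for all $l$. So $\alpha^2$ and $\beta^2$ are conjugate elements of $\Q(\xi)$. As $N(b)\le H+O(1)$, the heights of $\theta$, $\xi$ and $\alpha^2$ are $O(H)$. The same holds on $S'$.

Divide \eqref{eq:first} for $i=j+1$ by \eqref{eq:first} for $i=j$. The left side becomes an algebraic number of degree at most four and height $O(W)$. For $B$ large, it equals $1$ by Liouville's inequality. Thus the quotient of the two values of $\xi^k(r+s\xi)$ lies in $\Q(\xi)\cap\Q(\xi')$.

This quotient is irrational. Indeed, the ratio of $\xi^k(r+s\xi)$ to its conjugate lies in $(\xi^{2k+2},\xi^{2k}]$, and $k_j\ne k_{j+1}$. Hence $\Q(\xi)=\Q(\xi')$.

Now take $i=j$. The factor $\xi^k/\xi'^{k'}$ is a unit of a real quadratic field, and its logarithm is $O(W)$ by \eqref{eq:first}. So its height is $O(W)$, and Liouville's inequality applies to \eqref{eq:first} itself. We conclude that
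\begin{equation}\label{eq:exact}
\theta y^{-2}(r+s\xi)=\theta'y'^{-2}(r'+s'\xi').
\end{equation}
Taking norms to $\Q$ gives
\begin{equation}\label{eq:norm}
\frac{n^2+rsd}{(d+K)^2}=\frac{n'^2+r's'd'}{(d'+K)^2}.
\end{equation}

\underline{\textit{Step 5: $d=d'$ and $n=n'$.}} Let $B_1$ be a large constant. Suppose first that $H,H'\le B_1\log L$. Then $2\Lambda$ is an integral combination, with coefficients $L^{O(1)}$, of the logarithms of $\alpha^2,\xi,\alpha'^2,\xi'$. These numbers have height $O(\log L)$, and $T\gg(\log L)^6$. So $\Lambda=0$ by Baker's theorem.

Taking the norm of $e^{2\Lambda}=1$ gives $(1+\theta)^n=(1+\theta')^{n'}$. Here $1+\theta$ and $1+\theta'$ are rationals greater than $1$ of height $O(\log L)$. Comparing the exponents of a prime shows that $n/n'$ is a ratio of integers of size $O(\log L)$. By \eqref{eq:ratio}, $n=n'$. Hence $\theta=\theta'$ and $d=d'$.

Suppose next that $\max(H,H')>B_1\log L$. If $s=0$ or $s'=0$, then $n=n'=1$ by \eqref{eq:ratio}, and \eqref{eq:norm} gives $d=d'$. Otherwise \eqref{eq:norm} shows that $|H-H'|\ll\log L$, and that
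\[
\frac{rs\,\xi}{r's'\xi'}=1+O\big(L^2(\xi+\xi')\big).
\]
The left side has height $O(\log L)$, with a constant independent of $B_1$. For $B_1$ large, it equals $1$. So the unit $\xi/\xi'$ is rational, and $d=d'$. Then \eqref{eq:norm} shows that $d$ divides $n^2-n'^2$, which is $O(L^2)$. Hence $n=n'$.

\underline{\textit{Step 6: the isometry.}} By \eqref{eq:norm} we now have $rs=r's'$, so $\{r,s\}=\{r',s'\}$.

If $(r,s)=(r',s')$, then $y=y'$ by \eqref{eq:exact}. By \eqref{eq:rec}, the triples $(a,b_k,b_{k+1})$ and $(a',b'_{k'},b'_{k'+1})$ have the same lengths. So an isometry takes $v$ to $v'$, a contradiction.

Otherwise $(r',s')=(s,r)$, and $\omega=(r-s)/n$ satisfies $0<|\omega|<1$. Equation \eqref{eq:exact} gives $\log(y/y')=\artanh(\omega\tanh H)$. Therefore
\[
|\Lambda|=n\,\big|\omega H-\artanh(\omega\tanh H)\big|
=n\int_0^H\frac{|\omega|(1-\omega^2)\tanh^2t}{1-\omega^2\tanh^2t}\,dt\gg\frac1n .
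\]
This contradicts \eqref{eq:second}.
\end{proof}

\begin{cor}\label{cor:fan}
Let $S$ and $S'$ be integral, and let $I$ be an interval on either torus of level at least $\Gamma\ge h/2$. In a uniform chain, $O((\log L)^4)$ links contain a fraction of $I$ of norm at most $1.9\,\Gamma$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:farey}(iv), each such fraction is a child of one of the two parents of the simplest fraction of $I$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Integral tori}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
\underline{\textit{Uniform chains of rank three.}} Let $G\ge h$. By Lemma \ref{lem:rank3}, the union of the frames with level in $[G,1.1G]$ has level at least $2G/3$. Each of these frames has a link containing a fraction of norm at most $1.1G$. By Corollary \ref{cor:fan}, there are $O((\log L)^4)$ of them. Summing over $O(\log L)$ values of $G$, the chain has $O((\log L)^5)$ points.

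\underline{\textit{Chains of rank two.}} Delete the links containing a fraction of gap at most $h$. By Proposition \ref{prop:fan}, there are $O(h^2(\log L)^4)=O((\log L)^{16})$ of them.

For a remaining link, let $u,u'$ be the simplest fractions of its hull, and put $\tau=\min(\gap(u),\gap(u'))>h$. Call the link \textit{special} if
\[
u'=u^*,\qquad\rho(u)\ne1,\qquad|E(u)|\le e^{-1.9\tau}.
\]
We claim that there are $O((\log L)^7)$ special links. By Lemma \ref{lem:g}(ii), they fall into $O((\log L)^3)$ classes, in each of which $\rho$ is fixed, $\tau$ lies in a range $[\Gamma,1.1\Gamma]$ with $\Gamma\ge h$, and the minimum defining $\tau$ is attained on a fixed torus.

Consider one class. By the definition of $E$ and by \eqref{eq:F}, both $N(u)$ and $N'(u')$ are constant on it up to errors $\preceq e^{-1.9\Gamma}$. Say that $\tau=N(a)$ for a parent $a$ of $u$; the other case is identical. If the class has at least three fractions $u$, then the open interval they span has level at least $0.9\Gamma$, by Lemma \ref{lem:three}. By Corollary \ref{cor:fan}, only $O((\log L)^4)$ links contain a fraction of this interval of norm at most $1.1\Gamma$.

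By Lemma \ref{lem:farey}(i), the fractions strictly between the parents of $u$ have norm at least $2\Gamma-O(1)$. So $a$ is the nearest fraction of norm at most $1.1\Gamma$ on one side of the link. It follows that $a$ takes $O((\log L)^4)$ values. Each $a$ has $O(1)$ children of the prescribed norm, and the claim follows.

Delete the special links as well. The chain breaks into $O((\log L)^{16})$ pieces. Fix a piece and $G\ge h$, and consider the subchain from its first to its last link of level at least $G$. Let $\nu$ be the level of this subchain.

If $\nu<2G/3$, then $G-\nu>\nu/2>h/2$, so Lemma \ref{lem:rank2} applies. Since $\min(\gap(u),\gap(u'))\le\nu/2+O(1)$, case (a) would make a link containing $u$ special. So case (b) holds, and $G-h/2\ge2G/3$.

Whatever the value of $\nu$, the hull of the subchain thus consists of at most two fractions and at most four intervals of level at least $2G/3$. By Corollary \ref{cor:fan}, the piece has $O((\log L)^4)$ links with level in $[G,1.1G]$. Summing over $G$ and over the pieces, the chain has $O((\log L)^{21})$ points.

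\underline{\textit{Arbitrary chains.}} Choose a maximal subset of a chain in which no three points are linearly dependent. It has $O((\log L)^5)$ points, and every point of the chain lies in the plane spanned by two of them. So the chain has $O((\log L)^{10+21})$ points. By Lemma \ref{lem:cover}, there are $O(h^4(\log L)^{31})=O((\log L)^{55})$ coincidences.
\end{proof}

\subsection{Markov numbers and ortho-integral tori}

\begin{proof}[Proof of Theorem \ref{thm:markov}]
On the modular torus, the isometry classes of simple closed geodesics correspond bijectively to unordered Markov triples, and $x(v)$ is three times the largest entry \cite{Cohn,MR}. So two triples with the same largest entry, at most $X$, give a coincidence of length at most $2\log 3X$. Theorem \ref{thm:integral} gives the first assertion. By \cite{Zag}, the number of triples with largest entry at most $X$ is $c(\log X)^2+O(\log X(\log\log X)^2)$, and the rest follows.
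\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ortho}]
Each simple orthogeodesic $\eta$ is disjoint from exactly one simple closed geodesic $\gamma$. This bijection commutes with isometries. Cutting along $\gamma$ and using the formula for right-angled pentagons, we get
\[
\cosh(\ell(\gamma)/2)=\sinh(\ell(\eta)/2)\,\sinh(\ell_\partial/4).
\]
So two simple orthogeodesics have the same trace exactly when their closed geodesics have the same length. The torus is integral by \cite{DL}, and we apply Theorem \ref{thm:integral} with $L=\log X+O(1)$.
\end{proof}

\subsection{Arbitrary tori}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $Y\lesssim Z$ if $Y\ll Z(\log L)^C$ for an absolute constant $C$. By Lemma \ref{lem:cover}, it suffices to show that a chain has $\lesssim L$ links. For $h\le G\ll L$, a \textit{$G$-run} is a maximal string of consecutive links of level greater than $G$. We first prove that there are $\lesssim G$ such runs.

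Divide the chain, from left to right, into maximal consecutive blocks of rank at most two. The union of two adjacent blocks has rank three. By Lemmas \ref{lem:rank3} and \ref{lem:farey}(iii), only $\lesssim1$ of these unions have level in any given unit interval. By Lemma \ref{lem:rank3}, those of level greater than $G+h$ all lie in one $G$-run. So it remains to consider $\lesssim G$ blocks.

Delete the links at the ends of these blocks that join them to other blocks. Also delete the links containing a fraction of norm at most $G$ and gap at most $h$. There are $\lesssim G$ of each kind.

In each block of rank two, further delete the links containing a fraction $u$ with $N(u)\le G$, $\rho(u)\ne1$ and $E(u)$ negligible. By Lemma \ref{lem:g}(ii) there are $\lesssim1$ values of $\rho$, and each determines $N(u)$ up to $O(1)$. So if the hull of the block on $S$ is $I$, these $u$ are lattice points within $O(1)$ of $\lesssim1$ arcs of length $O(G|I|)$. There are $\lesssim1+G|I|$ of them. The intervals $I$ are disjoint, so we have deleted $\lesssim G$ links in all.

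In each remaining piece, take the subchain from the first to the last link of level greater than $G$. Either its level exceeds $G-h/2$, or case (b) of Lemma \ref{lem:rank2} holds. In both cases its hull has $\lesssim1$ fractions of norm at most $G$, by Lemma \ref{lem:farey}(iii). So the piece meets $\lesssim1$ runs, and there are $\lesssim G$ runs in all.

Now we count links. For each link, let $u$ be whichever of the two simplest fractions of its hull has smaller norm, and let $a$ be a parent of $u$ of least norm. Write $H$ for the norm of $a$. A given $a$ has $O(L/H)$ children of norm $O(L)$, so it arises from $O(L/H)$ links. Those with $H\le h$ therefore account for $\lesssim L$ links.

Suppose that $2G/3<H\le G$ with $G\ge h$. By Lemma \ref{lem:farey}(i), the link lies in a $G$-run, and $a$ is the nearest fraction of norm at most $G$ on one side of the hull of that run. So there are $\lesssim G$ choices of $a$, which account for $\lesssim L$ links. Summing over $O(\log L)$ values of $G$ completes the proof.
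\end{proof}

\section{Further questions and remarks}\label{sec:questions}

We have not proved the uniqueness conjecture, nor that it has finitely many exceptions. Our argument plays several coincidences against each other, and says nothing about a coincidence that is alone in its product of cells. We have made no attempt to optimize the exponent $55$.

\begin{que}
Does an integral torus have only finitely many coincidences?
\end{que}

Integrality enters only in Steps 4 and 5 of Proposition \ref{prop:fan}, where approximate equations are made exact.

\begin{que}
Does Theorem \ref{thm:integral}, with some exponent, hold for all tori?
\end{que}

\begin{que}
On an arbitrary hyperbolic surface with geodesic boundary, other than a pair of pants, are almost all simple orthogeodesics determined by their length up to isometry?
\end{que}

\end{document}
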